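\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\ka}{\kappa}
\newcommand{\vr}{\varrho}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Small nodal sets of Steklov eigenfunctions]{A problem of Girouard and Polterovich and\\ small nodal sets of Steklov eigenfunctions}
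\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact manifold with boundary of dimension at least three carries a smooth metric with high-energy Steklov eigenfunctions whose nodal sets have bounded measure and whose boundary zeros collapse onto a closed curve. This disproves both lower bounds in the Steklov analogue of Yau's conjecture, and answers in the negative a question of Girouard and Polterovich on the density of the boundary zeros. The interior lower bound also fails for smooth convex planar domains.
\end{abstract}
\maketitle

\section{Introduction}

In~\cite[Open Problems 10 and 11]{GP}, Girouard and Polterovich ask whether the zeros of Steklov eigenfunctions behave like those of Laplace eigenfunctions. Let $(\Om,g)$ be a compact connected Riemannian manifold of dimension~$d$ with nonempty boundary~$M$, and let $Z(u):=u^{-1}(0)$ be the nodal set of a nonzero real solution to
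\begin{equation}\label{steklov}
\Delta u=0\quad\text{in }\Om\,,\qquad \pd_\nu u=\si u\quad\text{on }M\,.
\end{equation}
They propose, as the counterpart of Yau's conjecture, the estimates
\begin{equation}\label{conj}
c\si\leq \cH^{d-1}(Z(u))\leq C\si\,,\qquad c\si\leq \cH^{d-2}(Z(u)\cap M)\leq C\si
\end{equation}
for the Hausdorff measures, with constants depending only on $(\Om,g)$. They also ask whether $Z(u)$ is dense at the scale $1/\si$ in~$\Om$, and whether $Z(u)\cap M$ is dense at that scale in~$M$.

For Laplace eigenfunctions, density at the scale of the wavelength is classical, and the lower bound for the nodal measure holds for all smooth metrics by a theorem of Logunov~\cite{Lo}. The upper bound holds for analytic metrics~\cite{DF} but not for all smooth ones~\cite{OAI}. For the Steklov problem, the upper bounds in~\eqref{conj} are known in the analytic category~\cite{Ze,Zhu}, and the interior estimate holds in full on analytic surfaces~\cite{PST}. Bruno and Galkowski~\cite{BG} answered the interior density question by finding analytic planar domains whose eigenfunctions do not vanish on discs of a fixed radius. The best general lower bounds that we know of are far from~\eqref{conj}. In the interior they are $c\si^{1-d/2}$, due to Sogge, Wang and Zhu~\cite{SWZ}, and, for Euclidean domains, a positive constant, due to Decio~\cite{De}. On the boundary, Wang and Zhu~\cite{WZ} obtained $c\si^{2-d/2}$ when zero is a regular value.

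Our main result is that both conjectured lower bounds are false, and that the boundary zeros need not become dense at any scale.

\begin{theorem}\label{T.main}
Let $\Om$ be a compact connected manifold of dimension $d\geq3$ with nonempty boundary~$M$. There are a smooth metric on~$\Om$, a closed curve $\Ga\subset M$ and Steklov eigenfunctions $u_j$, with simple eigenvalues $\si_j\to\infty$ and having zero as a regular value, such that:
\begin{enumerate}
\item $Z(u_j)$ lies within distance $\si_j^{-1}(\log\si_j)^2$ of~$M$, and
\[
\lim_{j\to\infty}\cH^{d-1}(Z(u_j))=\cH^{d-1}(M)\,.
\]
\item $Z(u_j)\cap M$ lies within distance $\si_j^{-1/2}\log\si_j$ of~$\Ga$, and
\[
\cH^{d-2}(Z(u_j)\cap M)\leq \si_j^{2-d/2}(\log\si_j)^{d/2}\,.
\]
\end{enumerate}
If $\Om$ is the unit ball, the metric can be taken arbitrarily $C^\infty$-close to the Euclidean one.
\end{theorem}

Thus the bound of Wang and Zhu is sharp up to a logarithmic factor in every dimension $d\geq3$, and for $d\geq5$ the measure of the boundary zeros can tend to zero. In the interior, no lower bound that grows with~$\si$ is possible. The construction also shows that, away from the boundary, high-energy eigenfunctions can look like any harmonic function:

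\begin{theorem}\label{T.approx}
If $M$ is connected, the metric in Theorem~\ref{T.main} can be chosen so that every harmonic function in the interior of~$\Om$ is a locally uniform limit of Steklov eigenfunctions with eigenvalues tending to infinity.
\end{theorem}

The strategy comes from the work of Enciso, Hartley and Peralta-Salas on knotted zeros in the harmonic oscillator~\cite{EHP}. They choose a solution of a model equation with a structurally stable nodal set, approximate it by the field of suitably placed sources, and recover this field as a limit of high-energy eigenfunctions. For us the model is the Laplace equation itself. Steklov eigenfunctions decay faster than any power of~$\si$ away from the boundary~\cite{HL}, so a harmonic function of size $\si^{-K}$ is enough to determine their nodal set there. If the eigenfunction is a Gaussian beam along a curve $\Ga\subset M$, the same is true on most of the boundary. A very small change of the metric inside the beam acts as a source for such a function. A point-like source produces roughly a positive multiple of $\dist(\cdot,M)-1/\si$, which has no boundary zeros and vanishes along a single sheet parallel to~$M$. Multipole sources produce all the other harmonic functions.

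A non-oscillating term that dominates where the main term is small also underlies~\cite{BG} and the nodal voids for clamped plates of Enciso and Greilhuber~\cite{EG}. The scheme of correcting a quasimode by changing the metric, making the eigenvalue simple without changing the eigenfunction, and passing to a single limit metric is used for the Laplacian in~\cite{OAI}; see also~\cite{ADLT}.

Section~\ref{S.main} deduces both theorems from four lemmas, whose proofs occupy Sections~\ref{S.wave}--\ref{S.sweep}. In Section~\ref{S.remark} we disprove the interior lower bound for planar domains. We do not address the upper bounds in~\eqref{conj}, analytic metrics, or Euclidean domains of dimension $d\geq3$.

\section{Proof of Theorems~\ref{T.main} and~\ref{T.approx}}\label{S.main}

Write the points of $\RR^d$ as $(z,x')\in\CC\times\RR^{d-2}$, and let $\Ga$ be the circle $\{|z|=1,\ x'=0\}$ in the closed unit ball. Near $\Ga$ we use the coordinates $(\te,\eta,t)$ given by
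\[
(z,x')=(1-t)\big(\sqrt{1-|\eta|^2}\,e^{i\te},\eta\big)\,.
\]
A neighborhood of $\Ga$ in the ball is diffeomorphic to $\mathbb S^1\times\RR^{d-2}\times[0,1)$, so it can be embedded in a boundary chart of~$\Om$, with the boundary going to the boundary. We fix an embedding in~$\Om$ (the inclusion, if $\Om$ is the ball) and call a smooth metric \emph{admissible} if it is Euclidean in some neighborhood of~$\Ga$.

Fix an admissible metric~$g$. We denote by $t$ the distance to~$M$, by $\pd_T$ the tangential derivatives in a collar of~$M$, by $P$ the harmonic extension operator, with kernel $P(x,y')$, and by $\La:=\pd_\nu P$ the Dirichlet-to-Neumann map. Harmonic functions are identified with their boundary values when we apply~$\La$. In the collar, functions on $M$ are regarded as independent of~$t$. Throughout, $m$ is a large integer, and the positive constants $c,C$ may depend on every parameter that is fixed before~$m$.

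Let $\chi$ be a cutoff that equals~$1$ near $\Ga$ and is supported where $g$ is Euclidean. The function $\Real z^m$ is harmonic, homogeneous of degree~$m$, and exponentially small on the support of $\nabla\chi$. Hence the \emph{beam} $B:=P(\chi\Real z^m|_M)$ satisfies
\begin{equation}\label{beam}
B=\chi\Real z^m+O(e^{-cm})\,,\qquad (\La-m)B=O(e^{-cm})
\end{equation}
in every $C^l$ norm.

Next we place a source inside the beam, near the point $y\in\Ga$ with $\te=0$. Take a smooth function $\phi\geq0$ of integral~$1$, supported in the unit ball of $\RR^{d-1}$ and away from the line $\{\eta=0\}$, and set
\[
\de:=m^{-1/2}\,,\qquad s(\te,\eta):=\de^{1-d}\phi(\te/\de,\eta/\de)\,.
\]
Given an integer $J\geq2$ and $f\in C^\infty(M)$, the harmonic function
\[
h[f]:=\sum_{j=0}^J m^{-j}P\La^jf
\]
satisfies
\begin{equation}\label{telescope}
(\La-m)h[f]=-mf+m^{-J}\La^{J+1}f\,.
\end{equation}
We will take for $f$ the functions $\cD s$, where $\cD$ is a differential operator with constant coefficients in $(\te,\eta)$. Writing the boundary measure as $\omega\,d\te\,d\eta$, the corresponding multipole field is
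\[
Q_\cD(x):=\cD^{\mathrm t}\big[\omega P(x,\cdot)\big](y)\,.
\]
The first lemma, proved in Section~\ref{S.wave}, describes these functions in terms of the weights
\[
\vr(x):=\de+\dist(x,y)\,,\qquad \ka:=\vr^{-d}\,.
\]

\begin{lemma}\label{L.wave}
The function $h:=h[s]$ has the following properties.
\begin{enumerate}
\item In $\Om$ we have $|\nabla^lh|\leq C\ka\vr^{1-l}$ for each~$l$, and $h\geq\ka(ct-C/m)$.
\item On $M\setminus\supp s$, the function $q:=-\La s$ satisfies $c\ka\leq q\leq C\ka$. For each fixed~$\tau$, on the normal segments $0\leq t\leq\tau/m$ over this set we have
\[
h=q\Big(t-\frac1m\Big)+O\Big(\frac\ka{m^2\vr}\Big)\,,\qquad \pd_th=q+O\Big(\frac\ka{m\vr}\Big)\,,\qquad |\pd_T^lh|\leq\frac{C\ka}{m\vr^l}\,.
\]
\end{enumerate}
Moreover, if $\cD$ has order~$n$, then
\begin{equation}\label{crude}
\|P\La^j\cD s\|_{C^l(\Om)}\leq C\de^{1-d-j-l-n}\,,
\end{equation}
and $h[\cD s]\to Q_\cD$ locally uniformly in the interior of $\Om$ as $m\to\infty$.
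\end{lemma}

The second lemma, proved in Section~\ref{S.exact}, turns the sum of the beam and a small multiple of $h[f]$ into an exact eigenfunction. Here $\zeta$ is a fixed smooth function on $[0,\infty)$ that equals~$1$ near~$0$ and is supported in $[0,1)$.

\begin{lemma}\label{L.exact}
Fix $k\geq2$, $\alpha\in(0,1]$ and an operator~$\cD$. There are integers $K\geq10d$ and~$J$ for which the following holds, with $\ep:=m^{-K}$. For every large~$m$ there are a number $\lambda\in[\alpha,2\alpha]$ and an admissible metric~$g_m$, with $\|g_m-g\|_{C^k}\leq1/m$, such that $m$ is a simple Steklov eigenvalue of~$g_m$. It has an eigenfunction of the form
\begin{equation}\label{U}
U=\chi\Real z^m+\ep h[f]-\ep\zeta(mt)f+E\,,\qquad f:=\cD s+\lambda s\,,
\end{equation}
where $\|E\|_{C^2(\Om)}\leq\ep^3$, and $\pd_tU=-mU$ on~$M$.
\end{lemma}

When $\cD=0$, the nodal set of $U$ can be described completely. This is done in Section~\ref{S.nodal}, and the result is as follows. It makes no difference whether distances and measures are computed with $g$ or with~$g_m$.

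\begin{lemma}\label{L.nodal}
Let $\cD=0$ and $\alpha=1$. For large~$m$, the gradient of $U$ does not vanish on $Z:=Z(U)$. The set $Z$ lies within distance $Cm^{-1}\log m$ of~$M$, the set $Z\cap M$ lies within distance $C(m^{-1}\log m)^{1/2}$ of~$\Ga$, and
\[
\cH^{d-1}(Z)=\cH^{d-1}(M)+o(1)\,,\qquad \cH^{d-2}(Z\cap M)\leq Cm^{2-d/2}(\log m)^{d/2-1}\,.
\]
\end{lemma}

The last lemma, needed only for Theorem~\ref{T.approx}, says that the sources of a harmonic function can be swept to the single point~$y$. Its proof is in Section~\ref{S.sweep}.

\begin{lemma}\label{L.sweep}
Suppose that $M$ is connected, and let $X$ be a compact subset of the interior of~$\Om$. For any smooth metric, every harmonic function in the interior can be approximated uniformly on $X$ by functions $Pf$ with $f\in C^\infty(M)$. If the metric is admissible, it can also be approximated by the functions~$Q_\cD$.
\end{lemma}

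Let $\cX$ be the closure of the set of admissible metrics in the space of smooth metrics on~$\Om$, with the $C^\infty$ topology. This is a Baire space. For each integer $i\geq2$, let $\cO_i\subset\cX$ consist of the metrics with a simple eigenvalue $\si>i$ whose eigenfunction $u$ satisfies $\nabla u\neq0$ on~$Z(u)$, together with
\begin{align*}
\max_{Z(u)}\dist(\cdot,M)&<\si^{-1}(\log\si)^2\,,& \big|\cH^{d-1}(Z(u))-\cH^{d-1}(M)\big|&<1/i\,,\\
\max_{Z(u)\cap M}\dist(\cdot,\Ga)&<\si^{-1/2}\log\si\,,& \cH^{d-2}(Z(u)\cap M)&<\si^{2-d/2}(\log\si)^{d/2}\,.
\end{align*}
A simple eigenvalue and its normalized eigenfunction depend continuously on the metric, the latter in $C^\infty(\Om)$. If $\nabla u\neq0$ on~$Z(u)$, the boundary condition shows that $Z(u)$ is a hypersurface meeting $M$ orthogonally. Small perturbations of~$u$ therefore move it by a $C^1$-small isotopy, and it follows that $\cO_i$ is open.

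By Lemmas~\ref{L.exact} and~\ref{L.nodal}, given an admissible metric~$g$ and any~$k$, the metrics $g_m$ belong to $\cO_i$ for large~$m$ and converge to $g$ in~$C^k$. Hence $\cO_i$ is dense, and $\bigcap_i\cO_i$ is residual in~$\cX$. Any metric in this intersection has the properties stated in Theorem~\ref{T.main}. The assertion about the ball follows because the Euclidean metric is admissible.

Suppose now that $M$ is connected. Take a countable dense set of functions $f_l\in C^\infty(M)$ and an exhaustion of the interior of $\Om$ by compact sets~$X_i$. Let $\cO_{il}$ be the set of metrics $g\in\cX$ having a simple eigenvalue $\si>i$ with an eigenfunction $u$ such that
\[
\max_{X_i}|u-P_gf_l|<1/i\,.
\]
This set is open. To see that it is dense, let $g$ be admissible and use Lemma~\ref{L.sweep} to choose $\cD$ with $|Q_\cD-P_gf_l|<1/(4i)$ on~$X_i$. Choose $\alpha$ so small that $2\alpha|Q_1|<1/(4i)$ on~$X_i$, and apply Lemma~\ref{L.exact}. The beam is exponentially small on~$X_i$, so Lemma~\ref{L.wave} gives
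\[
U/\ep=Q_\cD+\lambda Q_1+o(1)
\]
uniformly there. Since $P_{g_m}f_l\to P_gf_l$ uniformly, $g_m\in\cO_{il}$ for large~$m$. By the first part of Lemma~\ref{L.sweep}, every metric in the residual set $\bigcap_{i,l}(\cO_i\cap\cO_{il})$ satisfies the conclusions of both theorems.

\begin{remark}
The limit metric is Euclidean to infinite order along~$\Ga$, but need not be admissible. The logarithms in Theorem~\ref{T.main} leave room for the exponent $K$ to grow with~$k$.
\end{remark}

\section{Proof of Lemma~\ref{L.wave}}\label{S.wave}

The operator $P\La^j$ is a Poisson operator of order~$j$ \cite[Chapter~7, Sections 11 and~12]{Ta}. This means that its kernel is smooth off the diagonal of~$M$ and that, in boundary normal coordinates $x=(\bar x,t)$, it differs by a smooth function from an integral $\int e^{i(\bar x-y')\cdot\xi}p(\bar x,t,\xi)\,d\xi$ with
\[
|\pd_t^l\pd_{\bar x}^\beta\pd_\xi^\gamma p|\leq C(1+|\xi|)^{j+l-|\gamma|}(1+t|\xi|)^{-N}
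\]
for all~$N$. Since $\int(1+|\xi|)^n|\hat s(\xi)|\,d\xi\leq C\de^{1-d-n}$ for $n\geq0$, we obtain~\eqref{crude}. The symbol estimates also imply the usual bound $C\dist(x,y')^{1-d-j-l}$ for the $x$-derivatives of order~$l$ of the kernel. Using this bound when $\dist(x,y)\geq4\de$, and~\eqref{crude} otherwise, we find that $H_j:=P\La^js$ satisfies
\begin{equation}\label{Hj}
|\nabla^lH_j|\leq C\vr^{1-d-j-l}\,.
\end{equation}
When $x$ stays in a compact subset of the interior the kernels are smooth. There $P\cD s\to Q_\cD$ and the functions $P\La^j\cD s$ remain bounded, so $h[\cD s]\to Q_\cD$.

For $y'$ near~$y$, the kernel $P(x,y')$ differs from $\chi(x)$ times the Poisson kernel of the ball by a smooth function that vanishes for $x\in M$. Hence
\[
P(x,y')\geq c\,t(x)\dist(x,y')^{-d}
\]
when $x$ is also close to~$y$. For the remaining points~$x$ the same inequality follows from the positivity of the kernel, Hopf's lemma and compactness. Therefore
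\begin{equation}\label{H0}
H_0\geq c\,t\ka\,.
\end{equation}
As $m\vr\geq m^{1/2}$, item~(1) is a consequence of~\eqref{Hj} and~\eqref{H0}.

On $M\setminus\supp s$ we have $H_0=0$ and $\pd_tH_0=q=-H_1$, so $c\ka\leq q\leq C\ka$ by the same two estimates. On the normal segments in item~(2), $\vr$ is comparable to its value at the foot point, and Taylor's formula gives
\begin{gather*}
H_0=qt+O(t^2\ka/\vr)\,,\qquad \pd_tH_0=q+O(t\ka/\vr)\,,\qquad |\pd_T^lH_0|\leq Ct\ka\vr^{-l}\,,\\
H_1=-q+O(t\ka/\vr)\,.
\end{gather*}
Item~(2) follows by estimating all the other terms of $h=\sum_jm^{-j}H_j$ and of its derivatives with~\eqref{Hj}.

\section{Proof of Lemma~\ref{L.exact}}\label{S.exact}

We need three auxiliary results. The first one allows us to remove an error term from a set of small measure. It is valid for $d=2$ as well.

\begin{lemma}\label{L.thin}
Let $b\in C^\infty(M)$ satisfy $|b|\leq4m$, and $b\geq m$ outside a set $N$ of measure at most $m^{-d}$. If $m$ is large, then for each $r\in C^\infty(M)$ the equation $(\La+b)v=-r$ has a unique solution, and
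\[
\|v\|_{H^l}\leq C_l\|b\|_{C^l}^l\|r\|_{H^l}\,.
\]
\end{lemma}

\begin{proof}
The space $H^{1/2}(M)$ embeds in $L^p(M)$, where $p:=2(d-1)/(d-2)$ if $d\geq3$ and $p:=6$ if $d=2$. In both cases $d(1-2/p)>1$, so H\"older's inequality gives
\[
\|v\|_{L^2(N)}^2\leq C|N|^{1-2/p}\|v\|_{H^{1/2}}^2\leq o(m^{-1})\big(\langle\La v,v\rangle+\|v\|^2_{L^2}\big)\,.
\]
Consequently
\[
\langle(\La+b)v,v\rangle\geq\langle\La v,v\rangle+m\|v\|_{L^2}^2-5m\|v\|^2_{L^2(N)}\geq\tfrac m2\|v\|_{L^2}^2\,.
\]
The self-adjoint elliptic operator $\La+b$ is therefore invertible, and $\|v\|_{L^2}\leq\|r\|_{L^2}$. The higher estimates follow by iterating $\|v\|_{H^{j+1}}\leq C(\|r\|_{H^j}+\|b\|_{C^j}\|v\|_{H^j})$.
\end{proof}

To change the metric we use that, for $d\geq3$, any positive definite $g$-symmetric field of endomorphisms~$A$ defines a metric
\[
g_A:=(\det A)^{1/(d-2)}g(A^{-1}\cdot,\cdot)
\]
whose Dirichlet form is $\int_\Om\langle A\nabla u,\nabla v\rangle_g\,dV_g$. The boundary measures of $g_A$ and~$g$ coincide precisely when
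\begin{equation}\label{measure}
\langle A\nu,\nu\rangle(\det A)^{1/(d-2)}=1\quad\text{on }M\,.
\end{equation}

\begin{lemma}\label{L.metric}
There is $c_0>0$ with the following property. Let $W,U\in C^\infty(\Om)$, with $W$ harmonic and $\pd_\nu W=\si U$ on~$M$. Suppose that $S:=\supp(U-W)$ lies in a fixed collar of~$M$, and that $|\nabla(U-W)|<c_0|\nabla W|$ on~$S$. Then $U$ solves~\eqref{steklov} for a smooth metric $g'$ that equals $g$ outside~$S$. If, at a point of~$S$ and for $1\leq l\leq k+1$,
\[
|\nabla W|\geq L^{-1}\,,\qquad |\nabla^lW|\leq L\,,\qquad |\nabla^l(U-W)|\leq\gamma\leq\frac{c_0}{2L}\,,
\]
then the derivatives of $g'-g$ up to order~$k$ are at most $C\gamma L^{2k+1}$ at that point.
\end{lemma}

\begin{proof}
Near $S$, put $Y:=\nabla W$, $p:=\nabla U$, $\nu:=-\nabla t$ and
\[
A:=\frac{Y\otimes Y}{\langle Y,p\rangle}+\mu\Big(I-\frac{p\otimes p}{|p|^2}\Big)\,.
\]
For any $\mu>0$ this is positive definite and satisfies $Ap=Y$. When $Y=p$ and $\mu=1$ we have $A=I$, and the $\mu$-derivative of the left side of~\eqref{measure} is
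\[
1-\frac{\langle p,\nu\rangle^2}{|p|^2}+\frac{d-1}{d-2}>1\,.
\]
If $c_0$ is small, the implicit function theorem thus determines $\mu$ so that~\eqref{measure} holds. The resulting $A$ is a smooth function of $Y/|Y|$, $(p-Y)/|Y|$ and~$\nu$, and equals $I$ when $p=Y$. Extend it by $I$ and set $g':=g_A$. For every $\varphi\in C^\infty(\Om)$,
\[
\int_\Om\langle A\nabla U,\nabla\varphi\rangle=\int_\Om\langle\nabla W,\nabla\varphi\rangle=\si\int_MU\varphi\,,
\]
which is the weak form of~\eqref{steklov} for~$g'$. Finally, the derivatives of order $l\leq k$ of $Y/|Y|$ and of $(p-Y)/|Y|$ are bounded by $CL^{2l}$ and $C\gamma L^{2l+1}$, respectively. The last assertion follows from the chain rule.
\end{proof}

\begin{lemma}\label{L.simple}
Let $U$ be a Steklov eigenfunction of a smooth metric with eigenvalue $\si>0$. There are arbitrarily small smooth perturbations of the metric, supported in the interior, for which $U$ is still an eigenfunction and $\si$ is simple.
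\end{lemma}

\begin{proof}
Take a nonzero bump function $\psi\geq0$ supported in an interior ball where $\nabla U\neq0$, and let $\Pi$ be the orthogonal projection onto $(\nabla U)^\perp$. The metrics defined by $A_\tau:=I+\tau\psi\Pi$ keep the eigenpair $(\si,U)$. Suppose that $\si$ is a multiple eigenvalue along a sequence $\tau_n\searrow0$. Then there are eigenfunctions $V_n$ with this eigenvalue, normalized and orthogonal to $U$ in $L^2(M)$. A subsequence converges smoothly to an eigenfunction $V\perp U$ of the original metric.

Testing the equation for $V_n$ with $V$ and the equation for $V$ with~$V_n$, we get $\int\psi\langle\Pi\nabla V_n,\nabla V\rangle=0$. In the limit, $\Pi\nabla V=0$ where $\psi>0$. Hence $V=F(U)$ on some open set, and $F''=0$ because both functions are harmonic. By unique continuation $V=c_1U+c_2$ in~$\Om$. The boundary condition forces $c_2=0$, which contradicts $V\perp U$.
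\end{proof}

We now prove Lemma~\ref{L.exact}. Let $n$ be the order of~$\cD$. We will choose $K$ large in terms of $d$, $k$ and~$n$, and afterwards $J$ large in terms of these numbers and~$K$. Put $\beta:=\ep^2$ and
\[
W_0:=B+\ep h[\cD s]+\lambda\ep h[s]=B+\ep h[f]\,.
\]
By~\eqref{beam}, \eqref{telescope} and~\eqref{crude}, if $K\geq d+n$ we have $\|W_0\|_{C^l}\leq Cm^l$ and
\begin{equation}\label{residual}
(\La-m)W_0=-m\ep f+r\,,\qquad \|r\|_{C^l}\leq Cm^{(d+n+l-J)/2}\,.
\end{equation}

\emph{Step 1: The choice of~$\lambda$.} We claim that, for some $\lambda\in[\alpha,2\alpha]$, the subset $\{|W_0|\leq2\beta\}$ of $M$ has measure at most $\frac12m^{-d}$. At the points of this set where $|z|^m\geq\ep^{1/2}$, the estimate~\eqref{crude} implies $|\cos m\te|\leq C\ep^{1/2}m^{(d+n)/2}$. The measure of these points is bounded by a quantity of the same order.

The rest of $M$ does not meet $\supp s$, so $|h[s]|\geq c/m$ there by Lemma~\ref{L.wave}. For each of its points, the values of $\lambda$ for which $|W_0|\leq2\beta$ lie in an interval of length $Cm\beta/\ep=Cm\ep$. The claim follows from Fubini's theorem if $K$ is large.

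\emph{Step 2: Moving the error.} Let $\psi:\RR\to[0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$, and define on~$M$
\[
a:=\psi(W_0/\beta)\,\psi\big(\dist(\cdot,\Ga)/\beta\big)\,.
\]
Then $\|a\|_{C^l}\leq C(m/\beta)^l$, and $\{a<1\}$ has measure at most $m^{-d}$. Let $v$ be the solution given by Lemma~\ref{L.thin} with $b:=-m+2ma$ and $r$ as in~\eqref{residual}. The exponent in the bound for~$a$ does not depend on~$J$. Given any~$N$, we can therefore choose $J$ so that
\begin{equation}\label{v}
\|v\|_{C^{k+2}}+\|av\|_{C^{k+2}}\leq m^{-N}\,.
\end{equation}
The harmonic function $W:=W_0+Pv$ satisfies
\begin{equation}\label{W}
\pd_\nu W=m(W-\ep f-2av)\quad\text{on }M\,.
\end{equation}

\emph{Step 3: The metric.} Set
\[
U:=W-\ep\zeta(mt)f-2\zeta(t/\beta^2)av\,.
\]
If $N$ is large, $U$ has the form~\eqref{U}. By~\eqref{W}, we have $\pd_\nu U=\pd_\nu W=mU$ on~$M$. Let us check the remaining hypotheses of Lemma~\ref{L.metric}. The points of $S=\supp(U-W)$ are of two kinds.

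At the points with $t\leq1/m$ over $\supp s$ we have $|z|^m\geq c$, so $|\nabla W|\geq cm$ for large~$K$. Here we can take $L=Cm^{k+1}$ and $\gamma=C\ep m^{d+n+k+1}$, provided that $N$ is large. Then $\gamma L^{2k+1}=O(m^{-2})$ once $K$ is large enough. This fixes~$K$.

The other points of $S$ have $t\leq\beta^2$ and lie over $\supp a\setminus\supp s$. At their foot points $|W_0|\geq\beta$, so $|\pd_\nu W|\geq m\beta/2$ by~\eqref{v} and~\eqref{W}. Since $|\nabla^2W|\leq Cm^2$, it follows that $|\nabla W|\geq\beta$ at these points. Here we can take $L=1/\beta$ and $\gamma=Cm^{-N}\beta^{-2(k+1)}$, and $\gamma L^{2k+1}=O(m^{-2})$ if $N$ is large. This fixes $N$ and~$J$.

Lemma~\ref{L.metric} now yields a metric $g'$ with $\|g'-g\|_{C^k}=O(m^{-2})$ for which $U$ is an eigenfunction with eigenvalue~$m$. It is admissible because $f$ and $a$ vanish near~$\Ga$. We obtain $g_m$ from $g'$ by applying Lemma~\ref{L.simple}.

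\section{Proof of Lemma~\ref{L.nodal}}\label{S.nodal}

We absorb the factor $\lambda\in[1,2]$ into $s$, $h$ and~$q$, which does not affect Lemma~\ref{L.wave}. Near $\Ga$, let
\[
w:=|z|^m=(1-t)^m(1-|\eta|^2)^{m/2}\,,
\]
so that $\Real z^m=w\cos m\te$, and consider the tube $T:=\{w\geq\ep^2\}$. It is contained in a set of the form
\begin{equation}\label{tube}
t\leq Cm^{-1}\log m\,,\qquad |\eta|\leq C(m^{-1}\log m)^{1/2}\,.
\end{equation}
For each fixed~$\tau$, we have $w\geq c$ at the points with $t\leq\tau/m$ over $\supp s$. In particular, the term $\ep\zeta(mt)s$ of~\eqref{U} vanishes wherever $w=O(\ep^{1/2})$. By Lemma~\ref{L.wave}, there is a constant $c_1>0$ such that
\begin{equation}\label{positive}
h\geq c_1t\ka\quad\text{for }t\geq\tau_0/m
\end{equation}
if the constant $\tau_0\geq2$ is large enough. We will increase $\tau_0$ once more below.

\emph{The zeros outside $T$.} Here $U/\ep$ and its gradient differ from those of $h$ by $O(m\ep)$, which is negligible compared with $\ka/m$. By~\eqref{positive}, there are no zeros with $t\geq\tau_0/m$. For $t\leq\tau_0/m$, item~(2) of Lemma~\ref{L.wave} applies and gives
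\[
U=\frac{\ep q}m\big(mt-1+o(1)\big)\,,\qquad \pd_tU=\ep q\,(1+o(1))\,,\qquad \pd_TU=o(\ep q)\,.
\]
In particular $U<0$ on $M\setminus T$. Since $w$ decreases with~$t$, the part of each normal segment $0\leq t\leq\tau_0/m$ outside $T$ is an interval. It thus contains at most one zero, and exactly one if the foot point is not in~$T$. Hence $Z\setminus T$ is a graph of slope $o(1)$ over a subset of $M$ containing $M\setminus T$, and
\[
\cH^{d-1}(Z\setminus T)=\cH^{d-1}(M)+o(1)\,.
\]
Together with~\eqref{tube}, this also proves the assertions on the location of $Z$ and $Z\cap M$.

\emph{The zeros in $T$.} Let $R$ be a box in the coordinates $(\te,\eta,t)$, centered at a point $x\in Z$ and with sides $a_1,\dots,a_d\geq1/m$, and let $D:=(a_1\pd_1,\dots,a_d\pd_d)$ be the rescaled gradient. We say that $R$ is \emph{good} if $DU(x)\neq0$ and
\[
|D^2U|\leq C|DU(x)|\quad\text{on }R\cap\Om\,.
\]
In this case $DU$ is almost constant on a smaller concentric box~$cR$, so $Z\cap cR$ is a uniformly Lipschitz graph in the rescaled variables. Therefore
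\[
\cH^{d-1}(Z\cap cR)\leq Cm|R|\,.
\]
If $x\in M$, then $\pd_tU(x)=0$ and the same argument in $M$ gives
\[
\cH^{d-2}(Z\cap M\cap cR)\leq Cm\,\cH^{d-1}(R\cap M)\,.
\]

We claim that each $x\in Z\cap T$ is the center of a good box of one of two shapes: a cube of side $1/m$, or a box of side $1/m$ in $\te$ and~$t$ and of side $\ell:=(m\log m)^{-1/2}$ in the variables~$\eta$. Assume this for a moment. For each shape, choose a maximal family of such zeros whose boxes $\frac c4R$ are disjoint. The boxes $cR$ cover all the zeros in question and lie in a set of the form~\eqref{tube}, and the same can be done on~$M$. Adding up, we obtain
\[
\cH^{d-1}(Z\cap T)\leq Cm\Big(\frac{\log m}m\Big)^{d/2}\,,\qquad \cH^{d-2}(Z\cap M)\leq Cm\Big(\frac{\log m}m\Big)^{d/2-1}\,.
\]
The first quantity tends to zero because $d\geq3$, so the lemma follows.

To prove the claim we distinguish three cases. On boxes of either shape, $w$ and~$\ka$ are comparable to their values at the center and $|D^2\Real z^m|\leq Cw$. Also $|\nabla\Real z^m|\geq mw$. The term $E$ is negligible throughout, since $w\geq\ep^2$ at the center and $\ka\geq c$.

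\emph{Case 1: $w(x)\geq\ep^{1/2}$.} The derivatives of order $l\leq2$ of $U-\Real z^m$ are $O(\ep\de^{1-d}m^l)=o(wm^l)$, because $K\geq10d$. Hence the cube is good.

\emph{Case 2: $w(x)<\ep^{1/2}$ and $t\geq\tau_0/m$.} From $U(x)=0$ and~\eqref{positive} we get
\[
w(x)\geq\frac{c_1\tau_0}2\,\frac{\ep\ka}m\,.
\]
On the other hand, $|\nabla h|\leq C\ka$ with $C$ independent of~$\tau_0$. If $\tau_0$ is large, then $\ep|\nabla h|\leq mw/2$ at~$x$, so $|\nabla U(x)|\geq mw/3$. As $\ep|\nabla^2h|\leq C\ep\ka/\vr\leq Cm^2w$, the cube is good again.

\emph{Case 3: $w(x)<\ep^{1/2}$ and $\tau:=mt<\tau_0$.} Now $m|\eta|^2$ is comparable to $\log m$, and we use the second shape. The box lies over $M\setminus\supp s$, the quantity $\ell m|\eta|$ is comparable to~$1$, and $\ell/\vr\leq C/\log m$. Put $b:=\ep q/m$, evaluated at~$x$. Lemma~\ref{L.wave} gives $\ep|D^2h|\leq Cb$ on the box and, at~$x$,
\[
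\ep h=b(\tau-1)+o(b)\,,\qquad \ep D_th=b+o(b)\,,\qquad \ep|D_\te h|+\ep|D_\eta h|=o(b)\,.
\]
The equation $U(x)=0$ then reads $w\cos m\te=b(1-\tau)+o(b)$. Substituting this into the derivatives of $U$ at~$x$, we find
\begin{align*}
D_tU&=-\frac{w\cos m\te}{1-t}+b+o(b)=b\tau+o(b)\,,\\
D_\eta U&=-\frac{\ell m\eta}{1-|\eta|^2}\,w\cos m\te+o(b)=-b(1-\tau)\,\ell m\eta+o(b)\,,\\
D_\te U&=-w\sin m\te+o(b)\,.
\end{align*}
The first two lines give $|DU(x)|\geq cb$. Since $w|\sin m\te|\geq w-Cb$, the third one gives $|DU(x)|\geq w-Cb$. Hence $|DU(x)|\geq c(w+b)$, while $|D^2U|\leq C(w+b)$ on the box. The box is good, and the claim is proved.

\section{Proof of Lemma~\ref{L.sweep}}\label{S.sweep}

We argue by duality, as in~\cite{EHP}. Let $\mu$ be a finite signed measure on~$X$, and let $G$ be the solution to $-\Delta G=\mu$ with $G|_M=0$. Then $G$ is harmonic outside~$X$, and
\[
F(y'):=\int_XP(x,y')\,d\mu(x)=-\pd_\nu G(y')
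\]
is a smooth function on~$M$. Suppose that $F$ vanishes on a nonempty open subset of~$M$. The Cauchy data of $G$ vanish there, so by unique continuation $G=0$ on a connected collar of $M$ disjoint from~$X$. Thus $G$ has compact support in the interior, and for every function $v$ that is harmonic in the interior,
\[
\int v\,d\mu=-\int G\,\Delta v=0\,.
\]

By the Hahn--Banach theorem, it remains to check that $F$ vanishes on an open set whenever $\mu$ annihilates one of the two families in the statement. If $\mu$ annihilates all the functions~$Pf$, then $F\equiv0$. If $\mu$ annihilates all the functions~$Q_\cD$, then $F$ vanishes to infinite order at~$y$. For an admissible metric, $G$ extends harmonically across the sphere near~$y$ by Kelvin reflection. Hence $F$ is analytic near~$y$, and it vanishes in a neighborhood of this point.

\section{A remark about the two-dimensional counterpart}\label{S.remark}

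When $d=2$ the beam fills the whole boundary curve, and there is no room for the parallel sheet. The nodal set can still be confined to a thin layer, and this can be achieved with Euclidean domains. The following result shows that the lower bound $c\si$ of Polterovich, Sher and Toth~\cite{PST} does not extend from analytic to smooth surfaces.

\begin{theorem}\label{T.plane}
There are smooth strictly convex planar domains, arbitrarily $C^\infty$-close to the disc, with Steklov eigenfunctions $u_j$ such that $\si_j\to\infty$ and
\[
\cH^1(Z(u_j))\leq(\log\si_j)^2\,.
\]
\end{theorem}

\begin{proof}
Given a smooth weight $\rho$ on the unit circle that is $C^2$-close to~$1$, let $\Phi$ be a holomorphic function on the disc with $\Phi'\neq0$ and $|\Phi'|=\rho$ on the circle. It maps the disc onto a smooth strictly convex domain, distorts lengths by a factor of at most~$2$, and transforms~\eqref{steklov} into $\La u=\si\rho u$. We work with weights and eigenfunctions that are even in the angle~$\te$.

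By the Baire argument of Section~\ref{S.main}, it suffices to approximate in~$C^k$, for any given~$k$, each even trigonometric polynomial $\rho$ close to~$1$ by even weights with the following property. They have an arbitrarily large eigenvalue~$\si$, simple among even functions, whose nodal set is regular and has length less than $\frac12(\log\si)^2$. After scaling, we may assume that $\rho$ has mean~$1$.

The function $\xi(e^{i\te}):=\exp(i\int_0^\te\rho)$ extends to a conformal map of a thin annulus around the circle, with $|\xi|<1$ on its inner part. Set
\[
\ep:=m^{-k-1}\,,\qquad F:=\frac{\xi^m+\ep}{1+\ep\xi^m}\,.
\]
On the circle $|F|=1$, so $\pd_\nu\Real F=m\rho_1\Real F$ with $\rho_1:=|F'|/m$. This weight satisfies $\rho_1=\rho+O(\ep)$ and $\|\rho_1-\rho\|_{C^k}\leq C/m$. Let $\chi$ be a radial cutoff supported in the annulus and equal to~$1$ near the circle. As in~\eqref{beam},
\[
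W_0:=P(\Real F|_M)=\ep+\chi(\Real F-\ep)+O(e^{-cm})\,,
\]
and $r:=(\La-m\rho_1)W_0=O(e^{-cm})$, in every $C^l$ norm.

Take $\psi$ as in Section~\ref{S.exact}, let $a:=\psi(m^3W_0)$, and apply Lemma~\ref{L.thin} with $b:=-m\rho_1+3ma$. This gives an even, exponentially small function~$v$ such that $W:=W_0+Pv$ satisfies
\[
\La W=m\rho'W\,,\qquad \rho':=\rho_1-\frac{3av}W\,.
\]
Since $|W|\geq m^{-3}/2$ on $\supp a$, the weight $\rho'$ is smooth and exponentially close to~$\rho_1$.

The large eigenvalues of the weight $\rho$ come in pairs of the form $j+o(1)$, one pair for each integer~$j$; see~\cite{GP}. Exactly one member of each pair is even, because $\Real\xi^j$ and $\Imag\xi^j$ give an even and an odd quasimode. By the min-max principle, passing to $\rho'$ multiplies the even eigenvalues by factors $1+O(\ep)$. Hence $m$ is simple among even functions.

Finally, $\Real F=0$ precisely when $\xi^m$ lies on the arc
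\[
\gamma(\tau):=\frac{i\tau-\ep}{1-i\ep\tau}\,,\qquad -1\leq\tau\leq1\,.
\]
The zero set of $\Real F$ thus consists of $m$ arcs orthogonal to the circle, each of length at most
\[
\frac Cm\int_{-1}^1\frac{|\gamma'|}{|\gamma|}\,d\tau\leq\frac Cm\int_{-1}^1\frac{d\tau}{\sqrt{\tau^2+\ep^2}}\leq\frac{C\log m}m\,.
\]
Moreover, $|F'|\geq cm\ep$ where $|\xi^m|\geq\ep/2$, while $\Real F\geq\ep/4$ on the rest of the inner part of the annulus, and $|F''|\leq Cm^2$. The exponentially small corrections therefore create no new nodal lines and change the length of these arcs by a factor $1+o(1)$. The nodal set of $W$ is regular and has length $O(\log m)$, as required.
\end{proof}

\end{document}
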